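\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}

\title[Phase Portrait of Abresch-Langer Curves]{On the Global Phase Portrait of Abresch-Langer Curves under the Curve Shortening Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{ALtheorem}{Abresch-Langer Theorem}
\newtheorem*{Autheorem}{Au's Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{maincorollary}{Corollary}

\def\bn{{\boldsymbol\nu}}
\def\T{\mathbb T}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\calS{\mathcal S}
\def\calC{\mathcal C}
\def\calF{\mathcal F}

\begin{document}

\begin{abstract}
Abresch and Langer pictured their self-similar curves as a watershed between the curves that flow to a multiple circle and those that form cusps. Au confirmed this for the parallel curves of an Abresch-Langer curve. We establish the picture for general closed immersed curves, with no assumption of symmetry or convexity. For each rotation number, the curves that shrink to a point at the Type~I rate form a manifold with boundary. Its interior consists of the curves that become multiple circles. Its boundary, whose stratification we determine, consists of those that become Abresch-Langer curves. We also find all connecting orbits. Those leaving a given Abresch-Langer curve form a closed ball, and they reach exactly the multiple circle and the Abresch-Langer curves with fewer leaves, in every position.
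\end{abstract}

\maketitle

A closed immersed plane curve $\gamma_0$ of rotation number $m\ge1$ determines a maximal solution, $0\le t<T$, of the curve shortening flow
\begin{equation}\label{eq-csf}
\gamma_t=-\kappa\bn,\qquad \gamma(\cdot,0)=\gamma_0,
\end{equation}
with curvature $\kappa$ and outward unit normal $\bn$. An embedded curve ends in a round point, by the theorems of Gage and Hamilton \cite{GH} and Grayson \cite{Gr}. When $m\ge2$, a loop may collapse to a cusp \cite{An4,AV}. Alternatively the whole curve may shrink to a point at the Type~I rate, meaning that $\kappa^2(T-t)$ stays bounded, and then it becomes self-similar \cite{Hu}. This article determines how the initial curves with the various self-similar endings fit together.

Write $\bn=(\cos\theta,\sin\theta)$. Every curve will carry a continuous choice of $\theta$ with values in $\T=\R/2m\pi\mathbb Z$, and this choice is transported by the flow. A locally convex curve is then given by its support function $\langle\gamma,\bn\rangle$ on $\T$. Closed self-similar curves are locally convex, and after a dilation their support functions solve
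\begin{equation}\label{eq-shrinker}
\eta_{\theta\theta}+\eta=1/\eta,\qquad \eta>0 .
\end{equation}
The level sets of the first integral $\eta_\theta^2+\eta^2-2\log\eta$ are nested ovals around $\eta=1$. Their periods were found in \cite{AL}.

\begin{ALtheorem}
The minimal period of a nonconstant solution of \eqref{eq-shrinker} is a strictly decreasing function of $\max\eta\in(1,\infty)$, with range $(\pi,\sqrt2\,\pi)$.
\end{ALtheorem}

Throughout, we put
$$k=\lfloor\sqrt2\,m\rfloor .$$
For each integer $n$ with $k<n<2m$ there is exactly one solution $h_{m,n}$ with minimal period $2m\pi/n$ and a maximum at $\theta=0$. It supports the Abresch-Langer curve $\gamma_{m,n}$ with $n$ leaves, which is a multiple cover if $m$ and $n$ have a common factor. The solutions of \eqref{eq-shrinker} on $\T$ thus make up the sets
$$
E_k=\{1\},\qquad E_n=\{h_{m,n}(\theta-m\varphi/n):\varphi\in\R\}\quad(k<n<2m).
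$$
The first is the $m$-fold circle. We identify each of the others with the unit circle by means of $e^{i\varphi}$.

Abresch and Langer conjectured that $\gamma_{m,n}$ is a saddle point between the $m$-fold circle and singular curves. Their conjecture is the following result of \cite{Au}.

\begin{Autheorem}
For small $\varepsilon>0$, the flow of $\gamma_{m,n}+\varepsilon\bn$ becomes an $m$-fold circle. For small $\varepsilon<0$, it forms $n$ cusps.
\end{Autheorem}

This describes one line of perturbations. All of them share the symmetries of $\gamma_{m,n}$, which hide the other Abresch-Langer curves. Without symmetry, $\gamma_{m,n}$ has $2n$ unstable directions and the $m$-fold circle is itself unstable. Epstein and Weinstein \cite{EW} constructed local stable manifolds, and convergence to multiple circles under symmetry hypotheses was studied in \cite{EG,Wa}. Baldauf and Sun \cite{BS} used Au's theorem to compare entropies. Recent work on immersed curves \cite{A+,ASS} concerns the other singularities, while the classifications of ancient solutions in \cite{DHS,CSSZ} concern embedded curves. To our knowledge, it was not known which stable manifolds accumulate on which, nor whether a flow can lead from one Abresch-Langer curve to another.

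We answer these questions completely. After a translation and a dilation, a curve that shrinks to a point does so at the origin at time $1/2$. Let $\calS$ be the set of curves of rotation number $m$ that do this at the Type~I rate. For such a curve, $\gamma(\cdot,t)/\sqrt{1-2t}$ converges to one element of $E_k\cup\dots\cup E_{2m-1}$, which we call its \emph{limit}. Let $W_n\subset\calS$ consist of the curves with limit in $E_n$. Curves near a smooth curve $\gamma$ are written as $\gamma+f\bn$, with $f$ small in the little H\"older space $c^{2,\alpha}$. Neighbourhoods and submanifolds refer to these charts.

The answer is expressed by a model. For $k<n<2m$, consider the ball and the solid cone
\begin{gather*}
B_n=\{z=(z_{k+1},\dots,z_{n-1})\in\C^{n-k-1}:|z|\le1\},\\
\Lambda_n=\{(sz,s):z\in B_n,\ 0\le s<1\};
\end{gather*}
in particular $B_{k+1}=\{0\}$. To $z\in B_n$ we assign a self-similar curve $\omega(z)$. If $|z|<1$, it is the $m$-fold circle. If $|z|=1$ and $z_j$ is the first nonzero coordinate, it is the point $z_j/|z_j|$ of $E_j$.

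\begin{maintheorem}
Let $m\ge2$.
\begin{enumerate}
\item[(a)] The set $W_k$ is open in $\calS$ and is a $C^1$ submanifold of codimension $2k+1$ in the space of curves. For $k<n<2m$, the set $W_n$ is a $C^1$ submanifold of codimension $2n$.
\item[(b)] Let $\gamma\in W_n$ be smooth, $n>k$. There are a neighbourhood $V$ of $\gamma$ in $W_n$ and a homeomorphism of $V\times\Lambda_n$ onto a neighbourhood of $\gamma$ in $\calS$ with the following properties. It sends $(v,0,0)$ to $v$, and for $s>0$ it sends $(v,sz,s)$ to a curve with limit $\omega(z)$.
\item[(c)] Consider the locally convex ancient solutions of \eqref{eq-csf} of rotation number $m$ that shrink to the origin at time $1/2$, have diameter $O(\sqrt{-t}\,)$ as $t\to-\infty$, and are not self-similar. After rescaling, each converges as $t\to-\infty$ to some $\eta\in E_n$ with $n>k$. For every such $\eta$, the solutions coming from $\eta$ are, up to parabolic dilation, in one-to-one correspondence with $B_n$. The solution labelled $z$ depends continuously on $z$ and has limit $\omega(z)$.
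\end{enumerate}
\end{maintheorem}

The cone $\Lambda_n$ is a topological half-space, and its interior is the part with $|z|<1$. Thus (b) says that $\calS$ is a manifold with boundary, with interior $W_k$, and that the boundary consists precisely of the curves with an Abresch-Langer limit. This is the watershed property in its global form. The next statements are read off from the model; the last one also uses Huisken's monotonicity formula.

\begin{maincorollary}
\begin{enumerate}
\item[(i)] The closure of $W_j$ in $\calS$ is $W_j\cup\dots\cup W_{2m-1}$.
\item[(ii)] A nonstationary orbit of the rescaled flow from $\eta\in E_n$ to $\eta'\in E_j$ exists if and only if $j<n$. These orbits form an open ball of dimension $2(n-j-1)$. In particular, there is exactly one when $j=n-1$.
\item[(iii)] The Gaussian length $\int e^{-|\gamma|^2/2}ds$ of the curves in $E_n$ increases strictly with $n$.
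\end{enumerate}
\end{maincorollary}

For example, there are flows from $\gamma_{5,9}$ to $\gamma_{5,8}$, and from $\gamma_{4,7}$ to the double cover of $\gamma_{2,3}$.

Our main tool is the Sturm theorem on zeros. Henry \cite{He} and Angenent \cite{An1} first used it to prove transversality of invariant manifolds; see \cite{CR} for equations on a circle. For dissipative semilinear equations, connecting orbits on the circle were found in \cite{FRW}, and the boundaries of unstable manifolds were shown to be spheres, on an interval, in \cite{FR}. For semilinear equations with blow-up, see \cite{FM}. These results do not cover our equation, which is fully nonlinear and not dissipative. We use an a priori estimate in place of dissipativity, and we build $\calS$ one Fourier mode at a time by filling in Jordan curves.

In \S1 we normalize the flow and prove that $\calS$ is closed among locally convex curves. In \S2 we study the sets $W_n$ and reprove the part of Au's theorem that we need. The model is constructed in \S3, which gives (a) and (b). In \S4 it is applied to unstable manifolds to give (c).

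\section{Formulation and Estimates}

Fix $\alpha\in(0,1)$. Let $X=c^{2,\alpha}(\T)$ be the closure of the smooth functions in $C^{2,\alpha}(\T)$, and let $\calC$ be the open set of $u\in X$ with $u+u_{\theta\theta}>0$. In terms of the support function $h$, the flow \eqref{eq-csf} reads $h_t=-\kappa_h$, where $\kappa_h=1/(h+h_{\theta\theta})$. With $\tau=-\frac12\log(1-2t)$ and $u=e^\tau h$, it becomes
\begin{equation}\label{eq-flow}
u_\tau=u-\kappa,\qquad \kappa=\frac1{u+u_{\theta\theta}},
\end{equation}
and the normalized curvature satisfies
\begin{equation}\label{eq-curv}
\kappa_\tau=\kappa^2(\kappa_{\theta\theta}+\kappa)-\kappa .
\end{equation}
Equation \eqref{eq-flow} defines a local semiflow $\Phi_\tau$ on $\calC$. It is continuous in $(\tau,u)$, smooth in $u$, and smoothing for $\tau>0$ \cite{An3,Lu}. Its equilibria are the solutions of \eqref{eq-shrinker}.

Until the end of \S3 all curves are locally convex, and $\calS$ denotes the set of $u_0\in\calC$ whose flow shrinks to the origin at $t=1/2$. Proposition~\ref{prop-bounds} will show that the Type~I bound is then automatic. Note that every bounded solution of \eqref{eq-flow} on $[0,\infty)$ starts in $\calS$.

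The algebraic area $A(u)=\frac12\int u/\kappa$ satisfies $A_\tau=2A-2m\pi$; integrals are taken over $\T$ with respect to $\theta$. Suppose that $u_0\in\calS$. Since $h$ decreases to zero, $u$ is positive. Moreover $A(h)=A(u_0)-2m\pi t$ lies between $0$ and $\frac12\max h\int h$, so it tends to zero. Hence $A(u)=m\pi$ for all $\tau$. It follows that Firey's functional $\calF(u)=\int\log u$, \cite{Fi}, satisfies
\begin{equation}\label{eq-firey}
\frac{d\calF}{d\tau}=\int\Bigl(1-\frac\kappa u\Bigr)=-\int\frac{(u-\kappa)^2}{u\kappa}.
\end{equation}
Thus $\calF$ decreases strictly along nonstationary solutions in $\calS$. Combining this with a Harnack inequality is a familiar idea from the Gauss curvature flow; see \cite{GN}.

\begin{proposition}\label{prop-bounds}
Let $u_0\in\calS$ with $u_0\le K$, and let $\tau_0>0$. There are constants $C,\sigma$, depending only on $m,K,\tau_0$, such that
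$$
C^{-1}\le u\le C,\quad \kappa\le C\quad\text{for }\tau\ge\tau_0,
\qquad
\kappa\ge C^{-1}\quad\text{for }\tau\ge\tau_0+\sigma .
$$
\end{proposition}

\begin{proof}
The quantity $Q=\partial_t\log\kappa_h$ satisfies
$$Q_t=\kappa_h^2Q_{\theta\theta}+2\kappa_h(\kappa_h)_\theta Q_\theta+2Q^2 .$$
Hence $Q\ge-1/(2t)$, which is Hamilton's Harnack inequality \cite{Ha}. Let $t_0$ correspond to $\tau_0$ and put $b=2/\sqrt{2t_0}$. Then
\begin{equation}\label{eq-harnack}
\kappa_h(\theta,t)\le\tfrac b2\,\kappa_h(\theta,t')\qquad\text{for } t_0\le t\le t'<\tfrac12 .
\end{equation}
Since $h(\theta,t)=\int_t^{1/2}\kappa_h\,dt'$, we obtain $\kappa\le bu$, that is,
\begin{equation}\label{eq-super}
u_{\theta\theta}+u\ge\frac1{bu}\qquad\text{for }\tau\ge\tau_0 .
\end{equation}

Fix $\tau\ge\tau_0$ and put $\delta=(2b)^{-1/2}$. Where $u\le\delta$, we have $u_{\theta\theta}\ge1/(2bu)$. So $u>\delta$ at every local maximum $\theta_0$. As $u+u_{\theta\theta}>0$, we also have
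$$u(\theta)\ge u(\theta_0)\cos(\theta-\theta_0)\ge\tfrac12u(\theta_0)\qquad\text{for }|\theta-\theta_0|\le\pi/3 .$$
Let $\epsilon\le\delta/2$. Successive components of $\{u<\epsilon\}$ are separated by such an interval, so there are at most $3m$ of them. On each, $u_{\theta\theta}\ge1/(2b\epsilon)$ and $0<u<\epsilon$, so its length is at most $4\sqrt b\,\epsilon$. Therefore the negative part of $\log u$ has a bounded integral, and
$$
\tfrac{2\pi}3\log\bigl(\tfrac12\max u\bigr)-C\le\calF(u)\le\calF(u_0)\le2m\pi\log K .
$$
This bounds $u$ from above, and with it $\kappa\le bu$.

Suppose that $\min u<\delta$. To the right of a minimum point, $u$ increases up to a first critical point, where its value lies in $[\delta,C]$. By \eqref{eq-super}, the quantity $u_\theta^2+u^2-\frac2b\log u$ is nondecreasing on this interval. This bounds $-\log\min u$ from above.

Finally, we integrate $h_t=-\kappa_h$ between the times corresponding to $\tau-\sigma\ge\tau_0$ and $\tau$. By \eqref{eq-harnack},
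$$
e^\sigma u(\theta,\tau-\sigma)-u(\theta,\tau)\le\tfrac b4\,e^{2\sigma}\kappa(\theta,\tau).
$$
For $\sigma$ large the left side is at least $1$, which bounds $\kappa$ from below.
\end{proof}

\begin{corollary}\label{cor-closed}
The set $\calS$ is closed in $\calC$. For $u_0\in\calS$, all derivatives of $u$ and $\kappa$ are bounded on $\tau\ge1$, locally uniformly in $u_0$, and $u(\cdot,\tau)$ approaches one of the sets $E_n$.
\end{corollary}

\begin{proof}
By \eqref{eq-curv}, $\min\kappa(\cdot,\tau)\ge e^{-\tau}\min\kappa(\cdot,0)$. With Proposition~\ref{prop-bounds}, this makes \eqref{eq-curv} uniformly parabolic for $\tau\ge\tau_0$, locally uniformly in $u_0$. The Krylov-Safonov and Schauder estimates then bound all derivatives for $\tau\ge2\tau_0$. If a sequence in $\calS$ converges in $\calC$, take $2\tau_0$ smaller than the existence time of the limit. The bounds pass to the limit, whose solution is therefore global and bounded. Lastly, the set of accumulation points of a solution is connected, and by \eqref{eq-firey} it consists of equilibria.
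\end{proof}

\section{Stable Manifolds}

The difference of two solutions of \eqref{eq-flow} with curvatures $\kappa_1,\kappa_2$ satisfies
\begin{equation}\label{eq-lin}
w_\tau=a(w_{\theta\theta}+w)+w,\qquad a=\kappa_1\kappa_2 .
\end{equation}
The linearization of \eqref{eq-flow} is the same equation with $a=\kappa^2$. Let $Z(w)$ be the number of zeros of $w$ on $\T$. We use the Sturm theorem in the form of \cite{An2}: for a nonzero solution of a linear parabolic equation on a circle, $Z$ is finite for $\tau>0$, is nonincreasing, and drops at each time with a multiple zero. In particular, all zeros are simple except at isolated times.

Let $P_j$ be the space of trigonometric polynomials in $\theta/m$ of degree at most $j$. It has dimension $2j+1$, and its nonzero elements have at most $2j$ zeros.

At an equilibrium $\eta$, the linearized operator is $L=\eta^2(\partial_\theta^2+1)+1$, which is self-adjoint for the weight $\eta^{-2}$. It has eigenvalues
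$$\mu_0>\mu_1\ge\mu_2>\mu_3\ge\mu_4>\cdots$$
with orthonormal eigenfunctions $\phi_i$. The eigenfunctions for $\mu_{2j-1}$ and $\mu_{2j}$ have exactly $2j$ zeros, all simple. For the circle these eigenvalues equal $2-j^2/m^2$, so $\mu_{2k}>0>\mu_{2k+1}$. The test function in the next proof comes from the instability computation in \cite{Au}.

\begin{lemma}\label{lem-spectrum}
If $\eta\in E_n$ and $n>k$, then $\mu_{2n-1}>\mu_{2n}=0$.
\end{lemma}

\begin{proof}
We may take $\eta=h_{m,n}$. Then $L\eta=2\eta$ and $L\eta_\theta=0$. By \eqref{eq-shrinker}, $\eta$ and $1/\eta$ have the same mean value $c$, so $f=1-c\eta$ is orthogonal to $\eta$. Write $\eta=\sum a_\xi e^{i\xi\theta}$, where $\xi\in\frac nm\mathbb Z$. Using $1=\eta(\eta+\eta_{\theta\theta})$ and $\eta^{-2}=(\eta+\eta_{\theta\theta})^2$, we find
$$
\int\frac{fLf}{\eta^2}=\int\bigl(1+\eta^{-2}-2c^2\bigr)
=2m\pi\sum_{\xi\ne0}|a_\xi|^2(\xi^2-1)(\xi^2-2).
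$$
This is positive because $n^2>2m^2$. Hence $L$ has two positive eigenvalues on the even functions of period $2m\pi/n$. The second of these eigenfunctions has one zero in each half period, so it has $2n$ zeros on $\T$. Since $\eta_\theta$ also has $2n$ zeros, the two belong to $\mu_{2n-1}$ and $\mu_{2n}$ respectively.
\end{proof}

Each $E_n$, $k\le n<2m$, is therefore a normally hyperbolic manifold of equilibria. The invariant manifold theorems of \cite{BLZ1,BLZ2} provide a neighbourhood $N_n$ of $E_n$ and a $C^1$ submanifold $M_n\supset E_n$ of $\calC$ with the following properties; compare \cite{EW}.
\begin{enumerate}
\item[(M1)] Solutions starting on $M_n$ converge exponentially to points of $E_n$, and every solution that stays in $N_n$ for $\tau\ge0$ starts on $M_n$. The limit map $M_n\to E_n$ is a $C^1$ submersion whose fibres have codimension $2n+1$ in $X$. At $\eta\in E_n$, the tangent space of $M_n$ is spanned by the $\phi_i$ with $\mu_i\le0$.
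\item[(M2)] A linearized solution is bounded if its initial value is tangent to $M_n$. It decays exponentially if its initial value is tangent to a fibre.
\item[(M3)] Every solution that stays in $N_n$ for $\tau\le0$ converges to some $\eta\in E_n$ as $\tau\to-\infty$, and for very negative $\tau$ it lies on the local unstable manifold $U(\eta)$. This is a locally invariant $C^1$ graph over the span of the $\phi_i$ with $\mu_i>0$, tangent to that span at $\eta$. Each $u\in U(\eta)$ near $\eta$ has a backward orbit in $U(\eta)$, which stays within $C\|u-\eta\|$ of $\eta$ and converges to $\eta$.
\end{enumerate}
By Corollary~\ref{cor-closed} and (M1), each $u\in\calS$ has a limit $\ell(u)$. By interpolation, the convergence is exponential in every $C^r$.

\begin{lemma}\label{lem-zeros}
Let $u\in W_n$, and let $v\in\calS$ be different from $u$. The following hold for all $\tau\ge0$.
\begin{enumerate}
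\item[(i)] If $\ell(v)=\ell(u)$, then $Z(\Phi_\tau u-\Phi_\tau v)\ge2n+2$.
\item[(ii)] If $n>k$, then $Z(\Phi_\tau u-\Phi_\tau v)\ge2n$.
\item[(iii)] Let $w$ be a nonzero linearized solution along $\Phi_\tau u$. If $w$ decays exponentially, then $Z(w)\ge2n+2$. If $w$ is bounded and $n>k$, then $Z(w)\ge2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $Z$ is nonincreasing, it suffices to consider a sequence of times tending to infinity. Put $\eta=\ell(u)$. In cases (i) and (iii) we have a solution $w$ of \eqref{eq-lin} for which $a\to\eta^2$ and $\beta=\max|a_\tau/a|$ is integrable at infinity. Let $y=e^{-\tau}w$, so that $y_\tau=a(y_{\theta\theta}+y)$, and define
$$
J=\int\frac{y^2}a,\qquad R=\frac1J\int(y_\theta^2-y^2),\qquad I=\frac1J\int\frac{(y_\tau+Ry)^2}a .
$$
Integration by parts gives
$$
|(\log J)'+2R|\le\beta,\qquad |R'+2I|\le\beta|R| .
$$
Also $R\ge-\max a$. Hence $R$ is bounded, it has a limit $R_\infty$, and $I$ is integrable.

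Choose times tending to infinity along which $I\to0$. There $y/\sqrt J$ is bounded in $H^2$. A subsequence converges in $C^1$ to an eigenfunction of $L$ with eigenvalue
$$\mu=1-R_\infty=\lim_{\tau\to\infty}\tau^{-1}\log\|w\|_{L^2}.$$
If $w$ decays exponentially, then $\mu<0$ and the eigenfunction has at least $2n+2$ simple zeros. If $w$ is bounded and $n>k$, then $\mu\le0$ and it has at least $2n$. This proves (i) and (iii).

For (ii) we may now assume that $\eta'=\ell(v)\in E_j$ differs from $\eta$. By symmetry we may also assume that $j\le n$. If $j<n$, the Abresch-Langer theorem gives
$$\min\eta<\min\eta'\le\max\eta'<\max\eta .$$
So $\eta-\eta'$ alternates in sign at the $2n$ extrema of $\eta$. If $j=n$, then $\eta-\eta'$ has period $2m\pi/n$ and mean zero. In both cases it changes sign at least $2n$ times, and so does $\Phi_\tau u-\Phi_\tau v$ for large $\tau$.
\end{proof}

\begin{proposition}\label{prop-strata}
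Each $W_n$ is a $C^1$ submanifold of $\calC$, and $\ell:W_n\to E_n$ is a $C^1$ submersion whose fibres have codimension $2n+1$ in $X$. Property {\em(M2)} holds with $W_n$ in place of $M_n$. Each union $W_k\cup\dots\cup W_n$ is open in $\calS$.
\end{proposition}

\begin{proof}
Let $u\in W_n$. Take an open neighbourhood $N\subset N_n$ of $E_n$ whose closure contains no other equilibria. Choose $\tau_0$ with $\Phi_\tau u\in N$ for all $\tau\ge\tau_0$. We claim that the same holds for every $v\in W_n$ close to $u$.

Otherwise there are $v_i\to u$ in $W_n$ whose orbits first meet $\partial N$ after $\tau_0$ at times $\tau_i\to\infty$. By Corollary~\ref{cor-closed}, a subsequence of $\Phi_{\tau_i+\tau}v_i$ converges to a solution in $\calS$ through a point of $\partial N$. Along it, $\calF\ge\calF(\ell(u))$ because $v_i\in W_n$. Also $\calF\le\calF(\Phi_{\tau'}u)$ for every $\tau'$, by monotonicity. So $\calF$ is constant and the solution is an equilibrium, a contradiction.

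Thus $W_n=\Phi_{\tau_0}^{-1}(M_n)$ near $u$. For $0\ne w\in P_n$, the function $D\Phi_{\tau_0}(u)w$ has at most $2n$ zeros. By (M2) and Lemma~\ref{lem-zeros}(iii), it is not tangent to the fibre of $M_n$. Since $\dim P_n=2n+1$, the map $\Phi_{\tau_0}$ is transverse to that fibre. This proves the first two assertions. It also shows that $P_n$ is complementary to the tangent space of the fibre of $\ell$ at $u$.

Now let $v\in\calS$ be close to $u$. Suppose that $n>k$. The function $\ell(u)-1$ has $2n$ zeros, all simple, so $Z(\Phi_\tau v-1)=2n$ at some large time. By Lemma~\ref{lem-zeros}(ii), $v\notin W_j$ for $j>n$. Suppose that $n=k$. Then $v+p\in W_k$ for some $p\in P_k$. By Lemma~\ref{lem-zeros}, distinct elements of $\calS$ differ by a function with at least $2k+2$ zeros. Hence $p=0$.
\end{proof}

The next lemma is the part of Au's theorem that we need. We give a proof by counting zeros.

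\begin{lemma}\label{lem-au}
Let $\eta=h_{m,n}$, and let $u_0=\lambda\eta+c\in\calC$, with constants $\lambda>0$ and $c$, have area $m\pi$. If $\lambda<1$, then $u_0\in W_k$. If $\lambda>1$, then $u_0\notin\calS$.
\end{lemma}

\begin{proof}
Put $p=m\pi/n$. The solution is even about $\theta=0$ and about $\theta=p$. The maximum principle for $u_\theta$ and $\kappa_\theta$ shows that $u$ and $\kappa$ are nonincreasing on $[0,p]$. The curvature of $\eta$ is $\eta$ itself, and $A(u)=A(\eta)$ at all times. Hence
\begin{equation}\label{eq-area}
\int(u-\eta)\Bigl(\frac1\kappa+\frac1\eta\Bigr)=0=\int(u+\eta)\Bigl(\frac1\kappa-\frac1\eta\Bigr).
\end{equation}
So $u-\eta$ always changes sign, at least $2n$ times by symmetry. Initially it is strictly monotone on $[0,p]$. Therefore $Z(u-\eta)=2n$ for all $\tau$, and no multiple zero occurs. In particular, $u-\eta$ never vanishes at $0$ or $p$. It has the sign of $\lambda-1$ at $0$ and the opposite sign at $p$.

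Let $\lambda<1$. Then $\min\eta<u<\max\eta$. By \eqref{eq-area}, $\kappa-\eta$ also changes sign at all times. It solves a linear parabolic equation, and initially $1/\kappa-1/\eta=(\lambda-1)/\eta+c$ is strictly decreasing on $[0,p]$. The same argument gives $\min\eta<\kappa<\max\eta$. So the solution is global and bounded, and $u_0\in\calS$.

Now let $\lambda\ne1$ and $u_0\in\calS$. The limit has period $2p$ and a maximum at $0$. Since $2n>2m$, it is either $\eta$ or $1$. The first is excluded by Lemma~\ref{lem-zeros}(i), because $Z(u-\eta)=2n$. So the limit is $1$. This is impossible for $\lambda>1$, since then $u(0,\tau)>\eta(0)>1$.
\end{proof}

\section{The Boundary of the Round Basin}

We construct the model for a class of families that includes both general initial curves and unstable manifolds. Let $k<n<2m$. A \emph{family of level $n$} consists of a $C^1$ map $\Psi$ into $\calC$, defined near $0$ in a Banach space $Y$, and subspaces $F_k\subset\dots\subset F_{n-1}\subset Y$ with $\dim F_j=2j+1$, such that:
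\begin{enumerate}
\item[(F1)] $\Psi(0)\in W_n$, and $\Psi$ is transverse to $W_n$ at $0$;
\item[(F2)] for $0\ne w\in F_j$, the linearized solution $D(\Phi_\tau\circ\Psi)(0)w$ has at most $2j$ zeros at some time $\tau$.
\end{enumerate}
We write $S=\Psi^{-1}(\calS)$, $S_j=\Psi^{-1}(W_j)$ and $S_{>j}=\bigcup_{i>j}S_i$, and we abbreviate $\ell\circ\Psi$ to $\ell$. By Corollary~\ref{cor-closed} and Proposition~\ref{prop-strata}, $S$ and all $S_{>j}$ are closed. Let $\pi_j$ be the projection of $Y$ onto $Y_j=Y/F_j$.

\begin{lemma}\label{lem-graph}
After the domain of $\Psi$ is shrunk, $S=S_k\cup\dots\cup S_n$, and the following hold for $k\le j<n$.
\begin{enumerate}
\item[(i)] If $y\in S_{>j}$, $y'\in S$ and $\pi_jy=\pi_jy'$, then $y=y'$.
\item[(ii)] The map $(\pi_j,\ell):S_j\to Y_j\times E_j$ is a homeomorphism onto an open set.
\item[(iii)] If $j>k$ and $y\in S_j$, then $\Psi(y+\cdot\,)$, with $F_k,\dots,F_{j-1}$, is a family of level $j$.
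\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from Proposition~\ref{prop-strata}. Let $w$ be a unit vector of $F_j$. At some time, $D(\Phi_\tau\circ\Psi)(0)w$ has at most $2j$ zeros, all simple. The same is true of every function $C^1$-close to it. The unit sphere of $F_j$ is compact, so on a smaller domain (F2) holds at every point of $S$. Writing a difference as the integral of the derivative along a segment, we also get
$$
Z\bigl(\Phi_\tau\Psi(y)-\Phi_\tau\Psi(y')\bigr)\le2j\quad\text{for some }\tau,
$$
whenever $y,y'\in S$ and $0\ne y-y'\in F_j$. Comparison with Lemma~\ref{lem-zeros} gives (i) and the injectivity in (ii).

Let $y\in S_j$. By (F2) and Lemma~\ref{lem-zeros}(iii), $D\Psi(y)$ maps $F_j$ isomorphically onto a complement of the tangent space of the fibre of $\ell$. So $\Psi$ is transverse to that fibre, which gives (iii). Moreover, $S_j$ is a submanifold on which $(\pi_j,\ell)$ has an invertible differential, which gives (ii).
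\end{proof}

We need the Schoenflies theorem with parameters.

\begin{lemma}\label{lem-jordan}
Let $c_x:S^1\to\C$ be injective maps, jointly continuous in the point of $S^1$ and in a parameter $x$ from a metric space. They extend to jointly continuous embeddings $g_x$ of the closed unit disc onto the closed Jordan domains.
\end{lemma}

\begin{proof}
Let $f_x$ be the conformal or anticonformal map of the disc onto the Jordan domain that agrees with $c_x$ at $1$, $i$ and $-1$. It extends to a homeomorphism of the closures. Rad\'o's theorem \cite[Theorem~2.11]{Po} states that if parametrized Jordan curves converge uniformly to a Jordan curve, then their Riemann maps, normalized at a fixed interior point, converge uniformly on the closed disc. The preimages of the three chosen boundary points then converge as well. Hence $f_x$ and $f_x^{-1}\circ c_x$ depend continuously on $x$, in the uniform topology. Put $g_x(\rho\zeta)=f_x\bigl(\rho\,f_x^{-1}(c_x(\zeta))\bigr)$ for $0\le\rho\le1$ and $|\zeta|=1$.
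\end{proof}

\begin{proposition}\label{prop-model}
For every family of level $n$, there are a neighbourhood $V$ of $0$ in $S_n$ and a homeomorphism of $V\times\Lambda_n$ onto a neighbourhood of $0$ in $S$ with the following properties. It sends $(v,0,0)$ to $v$, and for $s>0$ it sends $(v,sz,s)$ to a point with limit $\omega(z)$. The sets with fixed $(v,s)$ correspond to the fibres of $\pi_{n-1}$.
\end{proposition}

\begin{proof}
We use induction on $n$, assuming the result for all families of lower level.

\medskip
\emph{Step 1. A proper projection.} By (F1), $S_n$ is a submanifold of codimension $2n$. By (F2) and Lemma~\ref{lem-zeros}(iii), its tangent space at $0$ meets $F_{n-1}$ trivially. So $\pi=\pi_{n-1}$ maps a neighbourhood of $0$ in $S_n$ diffeomorphically onto a hypersurface $H$ of $Y_{n-1}$.

Choose a closed complement and write $Y=F_{n-1}\times Y_{n-1}$. Let $D$ be a small closed ball about $0$ in $F_{n-1}$. By Lemma~\ref{lem-graph}(i), $S$ meets $D\times\{0\}$ only at $0$. Since $S$ is closed, it misses $\partial D\times O$ for some neighbourhood $O$ of $0$ in $Y_{n-1}$. Replace $S$ by its intersection with $D\times O$. Then $\pi:S\to O$ is \emph{proper}: a sequence in $S$ whose projections converge in $O$ has a subsequence converging in $S$.

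As the fibre over $0$ is $\{0\}$, we may take $O$ so small that $\pi(S_n)=H\cap O$. We may also choose coordinates in which $O=V\times(-1,1)$ and $H\cap O=V\times\{0\}$, with $V$ a ball. By Lemma~\ref{lem-graph}(i), the fibres over $H$ are single points, and we identify $V$ with $S_n$. Call a side of $H$ in $O$ \emph{occupied} if some point of $S$ lies over it.

\medskip
\emph{Step 2. The structure over an occupied side.} Suppose that $O_+=V\times(0,1)$ is occupied. In this step all sets are restricted to their parts over $O_+$, so that $S_n$ is absent. By choosing complements we write $Y_{j-1}=\C\times Y_j$, and thus $Y_j=\C^{n-1-j}\times O_+$.

The set $\Gamma_j=\pi_j(S_{>j})$ is closed, by properness. Let $I_j\subset Y_j\times E_j$ be the image of $S_j$. By Lemma~\ref{lem-graph}, $I_j$ is open and misses $\Gamma_j\times E_j$. By properness and the continuity of $\ell$ on $S_j$, it is closed in the complement of $\Gamma_j\times E_j$. Therefore
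\begin{equation}\label{eq-components}
\begin{gathered}
I_j\text{ is a union of components of }(Y_j\setminus\Gamma_j)\times E_j,\\
\text{and it is bounded over each point of }O_+.
\end{gathered}
\end{equation}
Take the largest $j$ with $S_j\ne\emptyset$. Then $\Gamma_j=\emptyset$, and \eqref{eq-components} forces $j=n-1$ and $I_{n-1}=O_+\times E_{n-1}$. If $j>k$, then $S_{j-1}$ accumulates at every point of $S_j$, by Lemma~\ref{lem-graph}(iii) and the induction hypothesis. So none of $S_k,\dots,S_{n-1}$ is empty.

Let $B^j\subset B_n$ be the closed unit ball in the variables $z_{j+1},\dots,z_{n-1}$. For $j=n-1,\dots,k$ we construct a continuous injection
$$\Theta_j:O_+\times B^j\to Y_j,$$
commuting with the projections to $O_+$, with two properties.
\begin{enumerate}
\item[($1_j$)] It maps $O_+\times\{|z|<1\}$ onto an open set $\Omega_j$, and $I_j=\Omega_j\times E_j$.
\item[($2_j$)] It maps $O_+\times\{|z|=1\}$ onto $\Gamma_j$, and the unique point of $S$ above $\Theta_j(q,z)$ then has limit $\omega(z)$.
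\end{enumerate}
Since $B^j$ is compact, such a map is a homeomorphism onto a closed set. For $j=n-1$ we have $B^j=\{0\}$, and we take the identity.

Suppose that $\Theta_j$ is given, with $j>k$. For $x\in\Omega_j$ and $\zeta\in E_j=S^1$, there is exactly one $y\in S_j$ with $\pi_jy=x$ and $\ell(y)=\zeta$. Define $c_x(\zeta)\in\C$ by
$$\pi_{j-1}y=(c_x(\zeta),x).$$
It is jointly continuous by Lemma~\ref{lem-graph}(ii). It is injective in $\zeta$ by Lemma~\ref{lem-graph}(i), applied with $j-1$. So $c_x$ is a Jordan curve; let $g_x$ be its extension from Lemma~\ref{lem-jordan}.

For $x\in\Gamma_j$, only one point of $S$ lies above $x$. Let $c_x$ and $g_x$ be the constant given by its $\C$-coordinate in $Y_{j-1}$. By properness, $c_{x'}\to c_x$ uniformly as $x'\to x$. A Jordan domain lies in the convex hull of its boundary, so $g_{x'}\to g_x$ as well. For $z=(z_j,z')\in B^{j-1}$ put
$$
\Theta_{j-1}(q,z)=\Bigl(g_x\bigl(z_j/\sqrt{1-|z'|^2}\,\bigr),\,x\Bigr),\qquad x=\Theta_j(q,z'),
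$$
where the constant value of $g_x$ is meant if $|z'|=1$. This map is continuous and injective, and it satisfies ($2_{j-1}$) by construction.

The image $\Omega_{j-1}$ of $O_+\times\{|z|<1\}$ consists of the points $(\xi,x)$ with $x\in\Omega_j$ and $\xi$ inside $c_x$. It is open and connected, and its boundary is $\Gamma_{j-1}$. So it is a component of $Y_{j-1}\setminus\Gamma_{j-1}$. Every other point of $Y_{j-1}\setminus\Gamma_{j-1}$ lies in an unbounded connected subset of some $(\C\times\{x\})\setminus\Gamma_{j-1}$. Indeed, this subset may be taken to be a plane, a punctured plane, or the exterior of a Jordan curve. Since $I_{j-1}$ is not empty, \eqref{eq-components} gives ($1_{j-1}$). This completes the construction.

By ($1_k$), ($2_k$) and Lemma~\ref{lem-graph}, $\pi_k$ is a continuous bijection of $S$ onto the image of $\Theta_k$. By properness it is a homeomorphism. We thus identify the part of $S$ over $O_+$ with $V\times(0,1)\times B_n$, the point $(v,s,z)$ having limit $\omega(z)$. The fibres over $H$ are points. Using properness once more, we conclude that the part of $S$ over $V\times[0,1)$ is $V\times\Lambda_n$, with all the stated properties.

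\medskip
\emph{Step 3. Exactly one side is occupied.} Let $\chi\in\{0,1,2\}$ be the number of occupied sides. We have shown that $S$ is the product of $V$ with a space made of $\chi$ copies of $\Lambda_n$ joined at a common vertex. Thus $0$ has arbitrarily small neighbourhoods $G$ in $S$ such that $G\setminus S_n$ has exactly $\chi$ components, each accumulating at $0$. At most one number has this property, so $\chi$ depends only on the germ at $0$ of the pair $(S,S_n)$.

For $u\in W_n$, let $\chi(u)$ be the number for the family $x\mapsto u+x$, with $Y=X$ and $F_j=P_j$. The product structure shows that $\chi(u)$ is locally constant on $W_n$. The orbit of $u$ joins $u$ to $E_n$ within $W_n$, and $E_n$ is connected. Hence $\chi(u)=\chi(h_{m,n})$.

For a general family, consider $\hat\Psi(y,x)=\Psi(y)+x$ on $Y\times X$, with the subspaces $F_j\times\{0\}$. This is again a family of level $n$. By (F1), its hypersurface meets $\{x=0\}$ transversally in $H$. An occupied side has points of $S$ over each of its points, so $\hat\Psi$ and $\Psi$ have the same $\chi$. On the other hand, $(y,x)\mapsto(y,\Psi(y)+x)$ identifies the pair of $\hat\Psi$ locally with $(Y\times\calS,Y\times W_n)$. Therefore $\chi=\chi(\Psi(0))=\chi(h_{m,n})$.

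It remains to treat the family $x\mapsto\eta+x$, where $\eta=h_{m,n}$. As the complement of $P_{n-1}$ we take the higher Fourier modes, and we take $D$ invariant under translations of $\theta$. For $\lambda$ near $1$, let $K_\lambda$ be the fibre of $S$ over $\pi((\lambda-1)\eta)$. Its points correspond to curves $\lambda\eta+p$ with $p\in P_{n-1}$.

For $\lambda<1$, there is a small constant $c$ with $A(\lambda\eta+c)=m\pi$. By Lemma~\ref{lem-au}, $K_\lambda$ then meets $S_k$. So $\chi\ge1$.

For $\lambda>1$, suppose that $K_\lambda$ is not empty. By Steps 1 and 2, it is a point or a closed ball. The shift $\theta\mapsto\theta+2m\pi/n$ acts on it and has a fixed point, by Brouwer's theorem. The only invariant elements of $P_{n-1}$ are the constants. So some $\lambda\eta+c$ lies in $\calS$, and it has area $m\pi$. This contradicts Lemma~\ref{lem-au}. Hence $K_\lambda$ is empty, one side is unoccupied, and $\chi=1$.
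\end{proof}

We can now prove parts (a) and (b) of the main theorem. Let $\gamma$ be a smooth immersed curve that shrinks to the origin at time $1/2$ at the Type~I rate. The rescaled curves have bounded curvature and stay in a bounded set. By Huisken's monotonicity formula \cite{Hu}, they have bounded length and converge smoothly along a sequence to a closed self-similar curve. So the rescaled curve has positive curvature at some time $\tau_1$. By \S2 it has a limit, say in $E_n$.

For small $f\in Y=c^{2,\alpha}(\gamma)$, let $\Psi(f)\in\calC$ be the support function at time $\tau_1$ of the rescaled flow of $\gamma+f\bn$. This is a smooth map. By Proposition~\ref{prop-bounds}, $\gamma+f\bn$ lies in the set $\calS$ of the main theorem exactly when $\Psi(f)$ lies in the set $\calS$ of \S1, and the two have the same limit.

Let $F_j$ be the trigonometric polynomials of degree at most $j$ in a parameter on $\gamma$. The normal component of a variation of the flow solves the linear equation $w_t=w_{ss}+\kappa^2w$. On a locally convex curve, this component is the variation of the support function. So the Sturm theorem gives $Z(D\Psi(0)w)\le2j$ for $0\ne w\in F_j$, which is (F2). Taking $j=n$ and using Lemma~\ref{lem-zeros}(iii), we see that $\Psi$ is transverse to the fibre of $\ell$, and hence to $W_n$. Part (a) now follows from Proposition~\ref{prop-strata}, and part (b) from Proposition~\ref{prop-model}.

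\medskip
{\em Remark.\/} The restriction of $\Psi$ to $F_n$ is also a family of level $n$. So every limit in $E_k\cup\dots\cup E_{n-1}$ is attained by perturbations of $\gamma$ that are arbitrarily small in $C^\infty$ and lie in a fixed space of dimension $2n+1$.

\section{Ancient Solutions}

By Proposition~\ref{prop-bounds}, the solutions in part (c) correspond to the bounded nonstationary solutions of \eqref{eq-flow} defined for all $\tau\in\R$. Parabolic dilation corresponds to translation of $\tau$.

\begin{proposition}\label{prop-ancient}
Let $\eta\in E_n$, $n>k$. There is a continuous injection $z\mapsto u_z$ of $B_n$ into $\calS$, with $\ell(u_z)=\omega(z)$, having the following properties. Each $u_z$ lies on a solution that tends to $\eta$ as $\tau\to-\infty$. Each nonstationary solution in $\calS$ that tends to $\eta$ as $\tau\to-\infty$ passes through exactly one $u_z$.
\end{proposition}

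\begin{proof}
Let $Y$ be the span of $\phi_0,\dots,\phi_{2n-1}$, and let $\Psi$ parametrize $U(\eta)$ as a graph over $Y$. Let $F_j$ be the span of $\phi_0,\dots,\phi_{2j}$. Condition (F1) follows from (M1) and Lemma~\ref{lem-spectrum}. For $0\ne w\in F_j$ and large $\tau$, the function $e^{\tau L}w$ is dominated by an eigenfunction with at most $2j$ zeros, all simple. This gives (F2), so $\Psi$ is a family of level $n$.

Here $Y_{n-1}$ is a line, and its coordinate is the coefficient $s$ of $\phi_{2n-1}$. By Proposition~\ref{prop-model}, we may choose the sign of $\phi_{2n-1}$ so that $s>0$ on $S\setminus\{0\}$. Moreover, each level set $S\cap\{s=s_0\}$ with small $s_0>0$ is a copy of $B_n$ on which the limit is $\omega$. These level sets shrink to $0$ as $s_0\to0$.

We claim that $y/|y|\to\phi_{2n-1}$ as $y\to0$ in $S\setminus\{0\}$. Suppose that $y_i\to0$ and $y_i/|y_i|\to w$. For each fixed $\tau$,
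$$
\frac{\Phi_\tau\Psi(y_i)-\eta}{|y_i|}\longrightarrow e^{\tau L}w\quad\text{in }C^1 .
$$
By Lemma~\ref{lem-zeros}(ii), the left side has at least $2n$ zeros. If $w$ had a nonzero component in $F_{n-1}$, then for large $\tau$ the right side would have at most $2n-2$ zeros, all simple. This contradiction proves the claim.

Along the flow we have $y_\tau=Ly+o(|y|)$. On $S\setminus\{0\}$, the claim therefore gives
$$s_\tau=(\mu_{2n-1}+o(1))\,s>0 .$$
Fix a small $s_0>0$, and let the $u_z$ be the images under $\Psi$ of the points of the level set $s=s_0$. By (M3), each has a backward orbit tending to $\eta$. On that orbit $s<s_0$, and backward orbits are unique by the Sturm theorem. So no orbit meets the level set twice. Conversely, a nonstationary solution in $\calS$ coming from $\eta$ lies in $\Psi(S)$ for very negative $\tau$. It stays there while $s$ increases exponentially, until it reaches $s_0$.
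\end{proof}

To finish the proof of part (c), let $u$ be a bounded nonstationary solution of \eqref{eq-flow} on $\R$. Then $u(\cdot,\tau)\in\calS$ for every $\tau$. We apply Proposition~\ref{prop-bounds} at arbitrarily early times, and find that $u$, $\kappa$, their reciprocals and all their derivatives are bounded on $\T\times\R$. By \eqref{eq-firey}, $u$ approaches one of the sets $E_n$ as $\tau\to-\infty$. By (M3), it converges to a point $\eta\in E_n$.

Proposition~\ref{prop-ancient} provides an orbit from every Abresch-Langer curve to the circle. So the circle minimizes $\calF$ among the equilibria. As $\calF$ decreases strictly along $u$, the point $\eta$ cannot be the circle. Thus $n>k$, and Proposition~\ref{prop-ancient} completes the proof.

\medskip
{\em Remark.\/} Two kinds of solutions lie outside the main theorem. These are the nonconvex curves that shrink to a point faster than the Type~I rate, and the ancient solutions whose diameter grows faster than $\sqrt{-t}$, such as those of \cite{AY}. The $m$-fold cover of the Angenent oval comes from a line of multiplicity $2m$ and behaves like the missing member $n=2m$ of the Abresch-Langer family. It would be interesting to know whether the locally convex ancient solutions that come from this line and shrink to a point also form a ball.

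\end{document}
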